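# Chaos in the restricted 3-body problem below the first critical value

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the planar circular restricted three-body problem has transverse homoclinic orbits around the heavier primary for an open and dense set of mass ratios and energies below the first critical value. Neither mass is assumed small. The proof continues a hypothetical saddle connection analytically to a small negative mass, where an imaginary collision destroys it.

## 1. Introduction

Poincaré discovered homoclinic tangles in the restricted three-body problem [Po], and they are expected to occur for essentially all masses and energies. Symplectic methods have since made the global structure of this system accessible. Albers, Frauenfelder, van Koert and Paternain [AFKP] showed that below the first critical value the regularized bounded energy hypersurfaces are of contact type. Their programme led to the recent proofs of Birkhoff's conjecture on global surfaces of section [LS, Re]. Such properties are shared by integrable flows, so they do not decide whether the motion is chaotic. We prove that it is, for generic values of the two physical parameters.

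We call the primaries the earth and the moon and give them masses $1-\mu$ and $\mu$. The energy $H$ in the rotating frame is normalized as in [AFKP], and $L_1$ is the Lagrange point between the primaries. For $c<H(L_1)$ we write $\Sigma_c^E$ for the component of $H^{-1}(c)$ around the earth. The component around the moon is obtained by exchanging $\mu$ and $1-\mu$.

**Definition 1.1.** We call $\Sigma^E_c$ *chaotic* if it contains a hyperbolic periodic orbit with a transverse homoclinic orbit, both free of collisions.

This is an open condition on $(\mu,c)$. Put
$$c_*(\mu)=H(L_1)\quad(\mu\le\tfrac12),\qquad c_*(\mu)=-\mu-\tfrac12\mu^2-\tfrac92(1-\mu)^{2/3}\quad(\mu>\tfrac12).$$

**Theorem A.** *For all but countably many $\mu\in(0,1)$, the energies $c$ for which $\Sigma_c^E$ is chaotic form an open and dense subset of $(-\infty,c_*(\mu))$. In particular, the chaotic pairs $(\mu,c)$ are open and dense in $\{c<c_*(\mu)\}$.*

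**Remark 1.2.** Around the heavier primary the theorem covers the whole range below the first critical value. Around the lighter one it leaves out the interval $[c_*(\mu),H(L_1))$, where our estimates for the retrograde orbit are not sharp enough. We do not prove that the exceptional parameters have measure zero, and we cannot decide a prescribed pair $(\mu,c)$.

The standard properties of horseshoes give the first corollary.

**Corollary 1.3.** *For the chaotic pairs of Theorem A the flow on $\Sigma^E_c$ has positive topological entropy and no nonconstant real-analytic integral. The number of its periodic orbits grows exponentially with the period. The spatial problem has positive entropy at these parameters as well.*

The proof also locates the horseshoes.

**Corollary 1.4.** *For all but countably many $\mu$ and a residual set of $c<c_*(\mu)$, there is an elliptic retrograde orbit in $\Sigma^E_c$ every neighbourhood of which contains a horseshoe.*

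The horseshoes previously known in this problem belong, as far as we know, to special regimes. They occur for small $\mu$ near a Lagrange point [LMS] or near collisions [BM], in the unbounded component [LlS, Xi, GMS], or at particular parameters treated by computer [Ca]. Liu and Salomão [LS] obtain homoclinic orbits for all masses slightly above $H(L_1)$. Homoclinic points at resonances were studied for small $\mu$ by Viswanath [Vi], who points out the difficulty of proving transversality. Positive entropy is generic among three-dimensional Reeb flows [CDHR], and homoclinic points generically accumulate on elliptic points [Ze]. Those theorems perturb in a function space and say nothing about a given two-parameter family.

The separatrices that we study are exponentially close to each other, and we never estimate their distance. If they coincide for an open set of parameters, they still coincide after analytic continuation. We continue them along a curve on which the retrograde orbit has a fixed rational rotation number, down to a small negative $\mu$. We then move along the complexified separatrix until it grazes a singularity of the moon's potential. There the averaged energy jumps, which is a contradiction.

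Analyticity in $\mu$ was used by Xia [Xi] to pass from small to large masses. Detecting splitting at complex singularities goes back to Lazutkin; see [Ge], and [BGG] for the three-body problem. Our estimates for the retrograde orbit follow Hill's treatment of the perigee [Hi]. They are carried out by hand in the appendix.

## 2. Elements of separatrix splitting

The pendulum field $\mathcal X_0(\theta,Y)=(Y,\sin\theta)$ has saddles at $(0,0)$ and $(2\pi,0)$, joined by the real separatrix $Y=2\sin(\theta/2)$. We consider maps
$$F=\mathrm{id}+\varepsilon\mathcal X,\qquad |\mathcal X-\mathcal X_0|<\eta_0,\quad 0<|\varepsilon|<\eta_0,\quad|\arg\varepsilon|<\eta_0. \tag{2.1}$$
Here $\mathcal X$ is holomorphic on a fixed neighbourhood in $\mathbb C^2$ of the closed separatrix, and $F$ depends holomorphically on parameters. By Gronwall's inequality, $O(1/|\varepsilon|)$ iterates of $F$ follow an orbit of $\mathcal X_0$ with error $O(\eta_0)$. The next lemma is standard; compare [FS].

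**Lemma 2.1.** *For small $\eta_0$ there are polydiscs $\mathcal B_-,\mathcal B_+$ about the two saddles, independent of $F$, each containing exactly one fixed point, which is hyperbolic. Let $W^u$ be the set of points whose backward orbit stays in $\mathcal B_-$, and $W^s$ the set of points whose forward orbit stays in $\mathcal B_+$. Both are holomorphic graphs, holomorphic in the parameters. If $\varepsilon\downarrow0$ and $\mathcal X\to\mathcal X_*$, they converge to the local invariant manifolds of $\mathcal X_*$.*

*Proof.* In eigencoordinates $F(x)=((1+\varepsilon)x_1+\varepsilon g_1,\ (1-\varepsilon)x_2+\varepsilon g_2)$. On a small polydisc, $g$ has small Lipschitz constant and is small compared with the radius. The forward orbits that stay there are the solutions of
$$x_1^n=-\varepsilon\sum_{j\ge n}(1+\varepsilon)^{n-j-1}g_1(x^j),\qquad x_2^n=(1-\varepsilon)^nx_2^0+\varepsilon\sum_{j<n}(1-\varepsilon)^{n-j-1}g_2(x^j).$$
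The sums $|\varepsilon|\sum|1\pm\varepsilon|^{\mp j}$ are at most $2$. So this is a contraction, uniformly in $\varepsilon$, with a holomorphic fixed point. The same applies to $F^{-1}$. A limit of the graphs consists of points whose $\mathcal X_*$-orbit stays in the polydisc. ∎

**Definition 2.2.** Let $x\in W^u$ and $F^N(x)\in\operatorname{int}\mathcal B_+$. This orbit segment is *joining* if $F^N$ maps a neighbourhood of $x$ in $W^u$ into $W^s$, for the given and all nearby parameters. The separatrices *coincide* if the segments following the real separatrix are joining.

A segment may leave the neighbourhood of the real separatrix, provided $F$ is continued analytically along it.

**Lemma 2.3.** *A joining segment remains joining when $x$ and the parameters are deformed continuously and $N$ is changed through values for which $F^N(x)$ stays in $\operatorname{int}\mathcal B_+$.*

*Proof.* For fixed $N$, the displacement of $F^N(x)$ from the graph $W^s$ is holomorphic in $x$ and the parameters, so the identity theorem applies. The permitted changes of $N$ do not affect membership in $W^s$. ∎

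We also use the following combination of [BW] and [KH, Supplement, §S.5].

**Theorem 2.4 (Burns–Weiss, Katok).** *Suppose that a smooth surface diffeomorphism has a cycle of hyperbolic periodic points in which the unstable manifold of each point crosses the stable manifold of the next one topologically. Then every neighbourhood of the cycle contains a compact invariant set of positive entropy, and hence a hyperbolic periodic orbit with a transverse homoclinic orbit.*

## 3. The retrograde orbit

Put the earth at $0\in\mathbb C$ and the moon at $1$, and reflect the plane so that retrograde motion is counterclockwise. With position $x=|x|e^{i\phi}$, momentum $\xi$ and $L=x\times\xi$,
$$H=\tfrac12|\xi|^2-\frac{1-\mu}{|x|}+L-\mu\mathcal R-\mu-\tfrac12\mu^2,\qquad \mathcal R=\frac1{|1-x|}-1-\operatorname{Re}x=\sum_{l\ge2}|x|^lP_l(\cos\phi),$$
where the $P_l$ are the Legendre polynomials. Evaluating the effective potential between the primaries gives
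$$-H(L_1)-\mu-\tfrac12\mu^2=\min_{0<d<1}\Big(\frac{1-\mu}d+\frac{d^2}2+\frac{\mu d^2}{1-d}\Big). \tag{3.1}$$
Taking $d=\frac12(1-\mu)^{1/3}$ shows that $c_*(\mu)\le H(L_1)$.

We replace the energy by a parameter $\sigma$, roughly the period of the retrograde orbit divided by $2\pi$. Put
$$n=1-\sigma,\qquad s=\mu\sigma^2,\qquad\kappa=n^2+\tfrac12s,\qquad a^3=(1-\mu)\sigma^2/\kappa,$$
$$c(\mu,\sigma)=-\mu-\tfrac12\mu^2-\frac{a^2}{2\sigma^2}\big(n^2-2n\sigma+\tfrac32s\big).$$
Write $|x|=ar$ and $r=e^\rho$. By Maupertuis' principle, the orbits of energy $c(\mu,\sigma)$ with $\dot\phi>0$ are the extremals $\rho(\phi)$ of
$$\mathcal L=N\sqrt{1+\rho'^2}-\sigma r^2,$$
where
$$N^2=(2n\sigma-n^2-\tfrac32s)r^2+2\kappa r+\sigma^2r^4+2s\sum_{l\ge2}a^{l-2}r^{l+2}P_l(\cos\phi).$$
For $\mu=0$ the circle $\rho=0$ is an extremal with Floquet multipliers $e^{\pm2\pi i\sigma}$.

Let $\mathcal Q$ be the set of $(\mu,\sigma)\in(0,1)\times(0,\frac19)$ with $c(\mu,\sigma)<c_*(\mu)$, and with $\sigma<\frac1{30}$ if $\mu>\frac12$. The main result of this section is the following.

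**Proposition 3.1.** *Every $c<c_*(\mu)$ equals $c(\mu,\sigma)$ for some $(\mu,\sigma)\in\mathcal Q$. There is an analytic family of retrograde orbits which over $\mathcal Q$ lie in $\Sigma_c^E$ and have multipliers $e^{\pm2\pi i\beta}$ with $0<\beta<\frac19$. Each $(\mu_0,\sigma_0)\in\mathcal Q$ is the endpoint of an analytic arc $\{(\mu,\sigma(\mu)):0\le\mu\le\mu_0\}$ along which the family is defined, $\beta$ is constant, and $\partial_\sigma\beta\ne0$.*

The proof needs complex $\sigma$. Let $\mathcal S$ be the set of $(\mu,\sigma)$ with $0\le\mu<1$, $|\arg\sigma|\le\pi/8$ and $0<|\sigma|\le\frac19$, where in addition $|\sigma|\le\frac1{18}$ if $\mu>\frac12$. The following lemma is proved in the appendix.

**Lemma 3.2.** *There is a family of even $2\pi$-periodic extremals with $|\rho|\le0.038$, holomorphic near $\mathcal S$, real for real $\sigma$, and zero for $\mu=0$. If $e^{2\pi i\beta}$ is a multiplier and $0\le\beta\le\frac19$, then*
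$$(w-2\beta+\beta^2+\epsilon_+)(w+2\beta+\beta^2+\epsilon_-)=b_+b_-,\qquad w=2\sigma-\sigma^2+\tfrac32s, \tag{3.2}$$
*with $|\epsilon_\pm|\le4.3|s|$ and $|b_\pm|\le12.6|s|$. For real $\sigma$ the $\epsilon_\pm$ are real and $b_+b_-\ge0$.*

*Proof of Proposition 3.1.*

**Step 1:** *The range of $\sigma$.* Let $\mu\le\frac12$. The minimum in (3.1) is attained at some $d\ge\frac12$, so it is at least $\frac32(1-\mu)^{2/3}(1+4\mu)^{1/3}$. Thus $c(\mu,\sigma)<H(L_1)$ and $\sigma\le\frac19$ imply
$$n^3(1-3\sigma)^3+\tfrac92sn^4\ge(n^2-2n\sigma+\tfrac32s)^3>27(\sigma^2+4s)n^4 .$$
Since $(1-3\sigma)^3-27\sigma^2n=1-9\sigma$, we get $\frac19-\sigma>11.5\,ns$. Consequently
$$\tfrac19-\sigma>10.2\,s,\qquad\tfrac19-\sigma>0.065\,\mu. \tag{3.3}$$
For the second inequality, note that otherwise $\sigma\ge0.0786$ and $11.5\,n\sigma^2>0.065$.

In particular $c(\mu,\frac19)\ge H(L_1)$. For $\mu>\frac12$, direct evaluation gives $c(\mu,\frac1{30})>c_*(\mu)$. As $c\to-\infty$ for $\sigma\to0$, the first assertion follows. The orbit meets the segment between the primaries at a distance at most $1.04a$ from the earth, where the function in (3.1) is still decreasing. So it lies in $\Sigma^E_c$.

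**Step 2:** *Ellipticity.* Equation (3.2) has no solution with $\beta=0$, because $|w|-4.3|s|>12.6|s|$. Write $B=2\beta-\beta^2$. For real $\sigma$ the second factor of (3.2) is positive, so $B\le2\sigma-\sigma^2+5.8s$. For $\sigma=\sigma_0$ and $\mu\le\mu_0$ this gives, by (3.3),
$$B<\tfrac{17}{81}-0.078\mu_0\quad(\mu_0\le\tfrac12),\qquad B\le0.072\quad(\mu_0>\tfrac12). \tag{3.4}$$
Hence, as $\mu$ grows from $0$ to $\mu_0$, the trace of the monodromy reaches neither $2$ nor $2\cos\frac{2\pi}9$. The orbit at $(\mu_0,\sigma_0)$ is therefore elliptic, and its exponent $\beta_0$ satisfies (3.4).

**Step 3:** *The level curve.* Fix $\beta=\beta_0$ and $\mu\in[0,\mu_0]$. Consider the sector $|\arg\sigma|\le\pi/8$, of radius $\frac19$ if $\mu_0\le\frac12$ and of radius $\frac1{18}$ otherwise. Equation (3.2) clearly fails near $\sigma=0$. We claim that it also fails on the boundary.

On the sides $|\operatorname{Im}w|\ge0.68|\sigma|$, $\operatorname{Re}w\ge1.76|\sigma|$ and $|s|\le|\sigma|/18$. The left side of (3.2) then has modulus at least $0.44\cdot1.52|\sigma|^2$, and the right side at most $0.49|\sigma|^2$.

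On the arc $|\sigma|=\frac19$ we have $|w|\ge(17+1.5\mu)/81$. The two factors have moduli at least
$$\tfrac{17}{81}-0.0346\mu-B>0.0434\mu\qquad\text{and}\qquad0.166+B .$$
If $B\ge0.14$, their product exceeds $0.0132\mu$. If $B\le0.14$, it exceeds $0.052\cdot0.166$. In both cases it exceeds $0.0242\mu^2\ge|b_+b_-|$.

On the arc $|\sigma|=\frac1{18}$ the factors have moduli at least $0.022$ and $0.086$, while $|b_+b_-|<0.0016$. This proves the claim.

The number of $\sigma$ in the sector at which the trace equals $2\cos2\pi\beta_0$, counted with multiplicity, is therefore independent of $\mu$. For $\mu=0$ it is one. The solution $\sigma(\mu)$ is thus simple, real and analytic. ∎

## 4. The rotating Kepler problem with complex eccentricity

In this section and the next, $p/q\in(\frac89,1)$ is a fraction in lowest terms, and $\omega=q/p-1<\frac18$.

Rescale $x$ by $(1-\mu)^{1/3}$ and use Delaunay variables $(\Lambda,\ell,L,g)$. The Hamiltonian becomes $-1/(2\Lambda^2)+L-\mu\mathcal R$. The rescaling changes $\mathcal R$ by a dilation and a factor, both $1+O(\mu)$. These are absorbed by every error term below, and we suppress them.

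Let $u$ be the eccentric anomaly, $e=2\mathfrak e/(1+\mathfrak e^2)$ the eccentricity, and $\mathfrak r=1-e\cos u$. After complexification, $x$ and $\bar x$ become independent quantities
$$x=\Lambda^2e^{i(g+u)}\frac{(1-\mathfrak ee^{-iu})^2}{1+\mathfrak e^2},\qquad\tilde x=\Lambda^2e^{-i(g+u)}\frac{(1-\mathfrak ee^{iu})^2}{1+\mathfrak e^2},$$
and $\mathcal R=(1-x)^{-1/2}(1-\tilde x)^{-1/2}-1-\frac12(x+\tilde x)$. Regard $\mathcal R$ as a function of $(\Lambda,L,u,g)$. Hamilton's equations, multiplied by $\mathfrak r$, read
$$\begin{aligned}\Lambda'&=\mu\mathcal R_u,&u'&=\Lambda^{-3}-\mu\mathcal R_\Lambda+\mu e_L\sin u\,\mathcal R_g,\\ L'&=\mu\mathfrak r\mathcal R_g,&g'&=\mathfrak r-\mu\mathfrak r\mathcal R_L-\mu e_L\sin u\,\mathcal R_u .\end{aligned} \tag{4.1}$$
They are holomorphic also at $\mathfrak r=0$.

### 4.1. The return map

For $\mu=0$ the torus $\Lambda^3=\omega$ of an energy level is filled with periodic orbits, on which $u$ advances by $2\pi p$. From now on $\mathfrak e$ and $L_0$ denote the values on this torus, and $\mathfrak e$ replaces the energy as a parameter. It is small, nonzero and complex. Put
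$$\chi=-ip(g-\omega\ell)+q\log(-\mathfrak e),\qquad z=e^\chi,\qquad\tilde z=\mathfrak e^{2q}/z,\qquad y=-\mathfrak ee^{iu}.$$
The variable $\chi$ is constant along the periodic orbits. On the torus, for $|\mathfrak e|/2\le|y|\le3$ and up to factors $1+O(\mathfrak e^2/y)$,
$$x=\Lambda^2e^{-\chi/p}y^{1+\omega}e^{\omega y},\qquad\tilde x=\Lambda^2e^{\chi/p}y^{-1-\omega}e^{-\omega y}(1+y)^2,\qquad\mathfrak r=1+y. \tag{4.2}$$

We integrate along horizontal lines in the $u$-plane, on which $|y|=y_1$ is constant. Let $y_1\le3$. Since $\omega(1+y_1)^2<2$, both $|x|$ and $|\tilde x|$ in (4.2) are largest where $y=y_1$. The product of the maxima is $\Lambda^4(1+y_1)^2<1$, because $\Lambda^2<\frac14$.

As a function of $y>0$, $\tilde x$ decreases until the smaller root $y_*\in(1,3)$ of $\omega y^2-(1-2\omega)y+1+\omega$. There it has a nondegenerate minimum. Let $z_*>0$ be the value of $z$ for which this minimum is $1$. This is our *imaginary collision*: the orbit is tangent to the line $\tilde x=1$, on which the complex distance to the moon vanishes.

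For $|\tilde z|\le|z|<z_*$ we use the line on which the two maxima are equal, or the line $|y|=y_*$ if that comes first. On it $|x|,|\tilde x|<1$, and for $|z|=|\tilde z|$ it is close to the real axis. For $|\tilde z|>|z|$ we proceed symmetrically.

Let $F$ be the return map of (4.1) on the energy level, from a section $u=\mathrm{const}$ along such a line to $u+2\pi p$. For $\mu<0$ put
$$\varepsilon^2=-12\pi^2p^4\omega^{8/3}\mu,\qquad\varepsilon Y=6\pi ip^2\omega^{5/3}(L-L_0).$$
The energy relation gives $\Lambda=\omega^{1/3}-\omega(L-L_0)+O(\varepsilon^2Y^2+\varepsilon^2\mathcal R)$. With $\mathcal N=|\mathcal R|+|\nabla\mathcal R|$, the equations (4.1) become
$$\frac{d\chi}{du}=\frac{\varepsilon\mathfrak rY}{2\pi p}+O(\varepsilon^2Y^2+\varepsilon^2\mathcal N),\qquad\frac{dY}{du}=-\frac{\varepsilon\mathfrak r\mathcal R_\chi}{2\pi p}\big(1+O(\varepsilon Y+\varepsilon^2\mathcal N)\big). \tag{4.3}$$
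Hence, on compact sets where $|z|,|\tilde z|<z_*$,
$$F=\mathrm{id}+\varepsilon\,(Y,-V_\chi)+O(\varepsilon^2),\qquad V(\chi)=\frac1{2\pi p}\int\mathfrak r\mathcal R\,du ,$$
where the integral is taken on the torus.

Each orbit segment below uses boundedly many lines. Passing to a neighbouring line is the holonomy along a vertical segment. It conjugates the return maps and is $\mathrm{id}+O(\varepsilon)$ in $(\chi,Y)$. We suppress these changes of section.

### 4.2. The averaged potential

**Lemma 4.1.** *We have $V=\mathrm{const}+\Phi(z)+\Phi(\tilde z)$ with $\Phi(z)=\sum_{l\ge1}a_l(\mathfrak e^2)z^l$. The function $\Phi$ is holomorphic in $(z,\mathfrak e^2)$ near $\{|z|<z_*\}\times\{0\}$, and $a_l(0)>0$ for all $l$.*

*Proof.* Expand $(1-x)^{-1/2}(1-\tilde x)^{-1/2}=\sum m_jm_kx^j\tilde x^k$, with $m_j=4^{-j}\binom{2j}j$. Only the terms with $p\mid k-j$ survive the integration. Those with $k-j=pl>0$ give $a_lz^l$, and the symmetric ones give $a_l\tilde z^l$. Estimating $(x\tilde x)^j\tilde x^{pl}$ on $|y|=y_*$ proves convergence.

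By (4.2), $a_l(0)$ is a positive combination of the coefficients of $y^{ql}$ in functions
$$(1+y)^Me^{-ty}=\sum g_jy^j,\qquad M\ge2pl+1,\quad t=\omega pl .$$
These satisfy $(j+1)g_{j+1}=(M-t-j)g_j-tg_{j-1}$. Since $\omega<\frac18$, we have $M-4t-j\ge(j+1)/3$ for $j<ql$. Induction gives $g_{j+1}\ge g_j/3>0$ in this range. ∎

For small $\mathfrak e$ the critical point of $\tilde x$ persists, at $u=u_*$ say. Its value is $1$ for some $\chi_*$ near $\log z_*$. Put $d=\chi_*-\chi$, and for small $d$ integrate along the line through $u_*$. As $p$ and $q$ are coprime, $\tilde x$ comes near $1$ only once in a period. There, with $u$ measured from $u_*$,
$$1-\tilde x=d/p+bu^2+O(|d|^2+|d|u^2+|u|^3), \tag{4.4}$$
while $x$ stays away from $1$. The constant $b$ is positive for $\mathfrak e=0$.

Thus $|1-\tilde x|\ge\mathrm{const}\,(|d|+u^2)$ in a sector $|d|\le d_0$, $|\arg d|\le2\pi/3$. Since $\int_{\mathbb R}(d/p+bu^2)^{-3/2}du=2p/(d\sqrt b)$, in this sector
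$$V_\chi=A/d+O(|d|^{-1/2}),\qquad V_{\chi\chi}=O(|d|^{-2}). \tag{4.5}$$
The constant $A$ is continuous in $\mathfrak e$ and positive for $\mathfrak e=0$. These estimates are uniform for small $\mathfrak e$.

### 4.3. The complex separatrix

Assume that $\mathfrak e^q$ is real, and put $z_0=|\mathfrak e|^q$. The averaged system $\chi''=-V_\chi$ has saddles at $\chi_\pm=\log z_0\pm i\pi$. Its energy is
$$\mathcal E=\tfrac12Y^2+V(\chi)-V(\chi_+).$$
Substitute $\chi=\log z_0\pm i(\theta-\pi)$ and rescale $Y$ and $\varepsilon$ using the factor $\sqrt{2a_1(0)z_0}$. Then $F$ takes the form (2.1) for small $\mathfrak e$ and $\mu$, so Section 2 applies. The two signs give the two branches of the separatrix. We treat the upper sign; for the lower one, replace $i$ by $-i$ in what follows.

Near $\chi_*$ the level $\mathcal E=0$ has the branch $Y_0(\chi)\sim i\sqrt{2A\log(1/d)}$. The time measured from the collision is
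$$\tau(\chi)=\int_{\chi_*}^\chi\frac{d\chi}{Y_0}=-\frac d{Y_0}\Big(1+O\big(1/\log|d|\big)\Big). \tag{4.6}$$
So $\arg\tau$ is close to $\arg d+\pi/2$. Fix $\tau_1>0$, small compared with $d_0$.

**Lemma 4.2.** *For small $\mathfrak e$ the averaged system has a continuous family of orbits from $\chi_-$ to $\chi_+$. It starts with the orbit near the real pendulum separatrix and ends with orbits that cross the box $|\operatorname{Re}\tau|\le\tau_1$ along $\operatorname{Im}\tau=\eta$, where $\eta$ decreases from $\tau_1$ to $0$. Outside this box they stay in a compact part of $\{|z|,|\tilde z|<z_*\}$. The same holds for the two halves of the limiting orbit $\eta=0$, which also tend to the saddles.*

*Proof.*

**Step 1:** *The case $\mathfrak e=0$.* In imaginary time $t$ the equation is $\chi_{tt}=\sum la_lz^l$. Integrating $\chi_t^2=2\Phi(z)$ shows that it has a solution
$$z(t)=\frac2{a_1t^2}e^{\psi(t)},\qquad\psi=\sum_{j\ge1}\psi_jt^{-2j},$$
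convergent for large $|t|$. It satisfies
$$\psi_{tt}-2t^{-2}\psi=2t^{-2}(e^\psi-1-\psi)+\sum_{l\ge2}la_l\Big(\frac2{a_1t^2}\Big)^le^{l\psi}.$$
The left side multiplies $\psi_j$ by $2j(2j+1)-2>0$. By Lemma 4.1 and induction, all $\psi_j$ are nonnegative.

For real decreasing $t$ the solution increases, and it is analytic as long as $z<z_*$. By Pringsheim's theorem the series converges until $z(t_*)=z_*$, for some $t_*>0$. Hence $|z(t)|\le z(|t|)<z_*$ for $|t|>t_*$.

The real-time orbits are the lines $t=t_*-i\tau$ with $\operatorname{Im}\tau$ constant. For $\operatorname{Im}\tau\ge0$ they lie in $|z|<z_*$, except at $\tau=0$, and they tend to $z=0$ at both ends.

**Step 2:** *The neighbourhood of $z=0$.* Put $X=\sqrt z-z_0/\sqrt z$. By symmetry in $z$ and $\tilde z$,
$$\Phi(z)+\Phi(\tilde z)-2\Phi(-z_0)=2(X^2+4z_0)G(X^2)^2,$$
where $G$ is holomorphic near $0$ and close to $\sqrt{a_1(0)/2}$. On $\mathcal E=0$ the motion is
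$$X'=iG(X^2)(X^2+4z_0),$$
and the saddles are $\pm2i\sqrt{z_0}$.

Fix a small $\delta$, so that $\operatorname{Re}G>0$ on $|X|\le2\delta$. In this disc the closed upper half-plane is forward invariant, and $|X-2i\sqrt{z_0}|/|X+2i\sqrt{z_0}|$ decreases exponentially. For $\mathfrak e=0$, an orbit starting on the upper half of $|X|=\delta$ enters $|X|<\delta/2$ without leaving $|X|<2\delta$. By compactness this persists for small $\mathfrak e$. So every orbit meeting the upper half of $|X|\le\delta$ converges to $\chi_+$. Likewise, the lower half converges to $\chi_-$ in backward time.

**Step 3:** *The family.* Take the orbits through a path that starts at $X=0$, runs along the real axis, passes to $\tau=i\tau_1$, and descends the imaginary $\tau$-axis. Those through $0\le X\le\delta$ are covered by Step 2. For $\mathfrak e=0$ the others reach the two half-discs in bounded time, by Step 1. This persists for small $\mathfrak e$, and Step 2 applies again. ∎

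## 5. Passing an imaginary collision

The goal of this section is the following statement.

**Proposition 5.1.** *Let $\mathfrak e\ne0$ be sufficiently small, with $\mathfrak e^q$ real. Then for all sufficiently small $\mu<0$ the separatrices of $F$ from $\chi_-$ to $\chi_+$ do not coincide. The same holds for the opposite branch.*

We fix $\mathfrak e$, and constants may now depend on it. Near the collision we use the section $u=u_*-\pi p$. If $|\mathcal E|\le1$, then $|Y|^2$ is comparable to $\log(1/|d|)$. A superscript $+$ denotes the image under $F$.

**Lemma 5.2.** *There are $K_0>0$ and $\gamma\in\mathbb C$ with the following property. Suppose that $|d|\le d_0/2$, $|\arg d|\le2$, $|\mathcal E|\le1$ and $|d|\ge K_0\varepsilon|Y|$. Then $F$ is defined and*
$$\chi^+=\chi+\varepsilon Y+O(\varepsilon^2/|d|),\qquad Y^+=Y-\varepsilon V_\chi+O(\varepsilon^2|Y|/|d|^2). \tag{5.1}$$
*If $\varepsilon\to0$ while $\zeta=-d/(\varepsilon Y)$ stays bounded, then*
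$$\zeta^+=\zeta+1+o(1),\qquad\mathcal E^+-\mathcal E=A\Big(\frac1{\zeta+\gamma}-\log\frac{\zeta+1}\zeta\Big)+o(1). \tag{5.2}$$

*Proof.* As long as $(\chi,\Lambda,L)$ stays within $O(\varepsilon Y)$ of its frozen value on the torus, (4.4) and the largeness of $K_0$ give $|1-\tilde x|\ge\mathrm{const}\,(|d|+u^2)$. The derivatives of $\mathcal R$ of order $j$ are then $O((|d|+u^2)^{-1/2-j})$. For $j\ge1$ their integrals are $O(|d|^{-j})$. Also $\varepsilon^2\mathcal N=O(\varepsilon^{1/2})$. Hence (4.3) gives, throughout the period,
$$Y(u)=Y+O(\varepsilon/|d|),\qquad\chi(u)=\chi+\frac{\varepsilon Y}{2\pi p}\int^u\mathfrak r\,du+O(\varepsilon^2/|d|).$$
Since $\varepsilon/|d|\le1/(K_0|Y|)$, the assumption on $(\chi,\Lambda,L)$ persists, and the first formula of (5.1) follows. Freezing the variables in $\mathcal R_\chi$ changes $Y^+$ by $O(\varepsilon^2|Y|/|d|^2)$. The error factor in (4.3) contributes $O(\varepsilon^2|Y|/|d|+\varepsilon^3|d|^{-5/2})$, which is no larger. This proves (5.1).

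Now let $\zeta$ stay bounded. Then $|Y|\to\infty$ and $\varepsilon^2/|d|=o(\varepsilon Y)$. For $u=O(\sqrt{|d|})$, the displacements of $\chi$, $\Lambda$ and $L$ are fixed multiples of $\varepsilon Y$, up to $o(\varepsilon Y)$. Along the true orbit, therefore,
$$1-\tilde x=(d-\gamma\varepsilon Y)/p+bu^2+o(d)$$
for a constant $\gamma$. We rescale $u$ by $\sqrt{|d|}$ and use dominated convergence, as for (4.5). This gives
$$Y^+-Y=-\frac{\varepsilon A(1+o(1))}{d-\gamma\varepsilon Y}=\frac{A+o(1)}{Y(\zeta+\gamma)} .$$
So $\zeta^+=\zeta+1+o(1)$, and $Y^2/2$ changes by $A/(\zeta+\gamma)+o(1)$. By (4.5), $V$ changes by $-A\log(d^+/d)+o(1)$. ∎

*Proof of Proposition 5.1.* Suppose that the separatrices coincide for a sequence $\varepsilon\to0$.

**Step 1:** *Orbits near the collision.* Consider the region
$$\mathcal W=\{|\tau|>K\varepsilon,\ -\tfrac15<\arg\tau<\pi+\tfrac15\},$$
where $K$ is a large constant. By (4.5), (4.6) and (5.1), points near $\overline{\mathcal W}$ with small $\mathcal E$ and $Y$ near the branch $Y_0$ satisfy
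$$\mathcal E^+-\mathcal E=O(\varepsilon^2/|\tau|^2),\qquad\tau^+-\tau=\varepsilon\big(1+O(|\mathcal E|+\varepsilon/|\tau|)\big). \tag{5.3}$$

Let an orbit enter the box at $\operatorname{Re}\tau=-\tau_1$ with $\mathcal E=o(1)$. As long as it stays in $\overline{\mathcal W}$, induction with (5.3) shows that $\operatorname{Re}\tau$ grows by at least $\varepsilon/2$ at each step, and that $\mathcal E=O(1/K)+o(1)$. Indeed, the first property gives
$$\sum_{|\tau_n|\ge M\varepsilon}\varepsilon^2/|\tau_n|^2=O(1/M)\qquad(M\ge K). \tag{5.4}$$
Each step is then within an angle $\frac1{10}$ of the horizontal. The total drift of $\operatorname{Im}\tau$ in the box is $O(1/K)+o(1)$.

**Step 2:** *A grazing orbit.* The incoming halves of the orbits in Lemma 4.2 extend to $\eta\ge-\eta_1$, for some small $\eta_1>0$. By Lemma 2.1 they are followed, with error $o(1)$, by a continuous family of $F$-orbits starting on $W^u$.

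Call such an orbit *good* if it crosses the box inside $\mathcal W$. By Step 1, a good orbit leaves the box close to one of the outgoing halves in Lemma 4.2, provided $\eta_1$ is small and $K$ is large. After a fixed further slow time it lies in $\operatorname{int}\mathcal B_+$.

The orbit with $\eta=\tau_1$ is good. The one with $\eta=-\eta_1$ is not, since it follows a horizontal line out of $\mathcal W$. Decrease $\eta$ to the first value at which the orbit is not good. This orbit stays in $\overline{\mathcal W}$ and touches $\partial\mathcal W$. It cannot touch one of the two rays, because the next or the previous point would lie outside $\overline{\mathcal W}$. So it touches $|\tau|=K\varepsilon$.

We have deformed a segment along the real separatrix continuously into this grazing orbit. By Lemma 2.3 it is joining, so it ends on $W^s$. By Lemma 2.1 its energy $\mathcal E$ tends to zero at the exit from the box, as well as at the entrance.

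**Step 3:** *The jump.* Pass to a subsequence along which $\zeta$ converges at the grazing point. By (4.6) and (5.2), the nearby points converge to $\zeta+n$, $n\in\mathbb Z$, and $\operatorname{Im}\zeta$ is close to $K$. Use (5.2) where $|\tau|\le M\varepsilon$, and (5.3) and (5.4) elsewhere. Let first $\varepsilon\to0$ and then $M\to\infty$. The total change of $\mathcal E$ across the box tends to
$$A\sum_{n\in\mathbb Z}\Big(\frac1{\zeta+n+\gamma}-\log\frac{\zeta+n+1}{\zeta+n}\Big)=A\big(\pi\cot\pi(\zeta+\gamma)+i\pi\big)=\frac{2\pi iA}{1-e^{-2\pi i(\zeta+\gamma)}} .$$
This is not zero, which contradicts Step 2. ∎

## 6. Continuation in the mass

### 6.1. The resonance

Let $(\mu_0,\sigma_0)\in\mathcal Q$ be a point at which $\alpha=1-\beta$ equals a rational number $p/q$. Then $p/q\in(\frac89,1)$ and $q\ge10$. By Proposition 3.1, $\mu$ and $\delta=\alpha-p/q$ are coordinates on a complex neighbourhood of the level arc through this point.

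Let $f$ be the area-preserving return map to $\phi=0$ near the retrograde orbit. For $\mu=0$, Delaunay variables conjugate it to the twist map
$$(\vartheta,I)\mapsto\big(\vartheta+2\pi/(1+\Lambda^3),\,I\big),\qquad I=\Lambda-L .$$
Here $d\Lambda/dI\ne0$ on the energy level, and $\sqrt Ie^{\pm i\vartheta}$ are holomorphic coordinates at the fixed point.

For general $\mu$, move the fixed point to the origin and make the linear part a rotation. Then apply the coordinate change belonging to $\mu=0$ and the same $\sigma$. Finally, carry out Birkhoff normalization up to the resonant terms of order $q$. Only the divisors $e^{2\pi ij\alpha}-1$ with $0<j<q$ occur. So these steps are real and holomorphic near the whole arc, and they are trivial for $\mu=0$. For $\delta=O(I)$ and bounded $\operatorname{Im}\vartheta$, the map $f^q$ becomes
$$\begin{aligned}\vartheta^+&=\vartheta+2\pi q\,\Omega(I)+\mu\,O(I^{q/2-1}),\\ I^+&=I+\mu I^{q/2}\big(C_+e^{iq\vartheta}+C_-e^{-iq\vartheta}\big)+\mu\,O(I^{(q+1)/2}),\end{aligned}$$
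where $\Omega=\delta+b_0I+O(I^2+\delta I)$ is holomorphic.

The coefficients $b_0$ and $C_\pm$ are holomorphic in $\mu$. At $\mu=0$ the twist $b_0$ is nonzero, and the $C_\pm$ are nonzero multiples of $a_1(0)>0$. Hence $b_0C_+C_-$ has finitely many zeros on the arc.

Away from these zeros, replace $\delta$ by a parameter $\varrho$ with $\Omega(\varrho^2)=0$. Write the resonant term as $C\sin\theta$, where $\theta=q\vartheta+\theta_0(\mu)$. Put
$$\varepsilon^2=2\pi q^2b_0C\mu\varrho^q,\qquad\varepsilon Y=2\pi q^2b_0(I-\varrho^2).$$
Since $\varepsilon/\varrho^2=O(\varrho)$, substitution gives
$$f^q=\mathrm{id}+\varepsilon\big(\mathcal X_0+O(\varrho)\big). \tag{6.1}$$
This is uniform along any compact path of $\mu$ that avoids the zeros. It is also uniform in a punctured disc about $\mu=0$. For real $\mu$ and $\varrho>0$ we choose the sign of $C$, by shifting $\theta$ by $\pi$, so that $\varepsilon>0$.

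**Proposition 6.1.** *Suppose that $b_0C_+C_-\ne0$ at $\mu_0$. Among the real $(\mu,\varrho)$ near $(\mu_0,0)$ with $\varrho>0$, those for which $W^u$ continues into $W^s$ along the real separatrix form an analytic subset with empty interior.*

*Proof.* The set is locally defined by the vanishing of the holomorphic displacement in Lemma 2.3. Suppose that it has an interior point. Then the separatrices coincide there in the sense of Definition 2.2.

Move $\mu$ along the arc towards $0$, passing the zeros of $b_0C_+C_-$ on small complex half-circles. At the same time turn the argument of $\varrho$ so that $\varepsilon$ stays positive. For small $|\varrho|$, condition (2.1) holds all the way by (6.1). By Lemma 2.3 the separatrices still coincide.

Once $\mu$ is small, the coordinates differ by $O(\mu)$ from those of the Kepler problem, and $\mathfrak e$ is a positive multiple of $\varrho$ up to a factor $1+O(\varrho^2)+O(\mu/\varrho^2)$. The map $f^q$ is conjugate by holonomy to the map $F$ of Section 4. Its saddle $\theta=0$ is close to one of the points $z=\tilde z=\pm\mathfrak e^q$.

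Turn $\varrho$ and $\mu$ in opposite directions, keeping $\varepsilon>0$, until this point lies on the negative real axis. The averaged system has real exponents there when $\mu<0$, by Section 4.3. So $\arg\mu$ is now close to $\pi$, and within (2.1) we may make $\mu$ negative. Finally let $\mu\uparrow0$ with $\mathfrak e$ fixed. The separatrices coincide throughout, which contradicts Proposition 5.1. ∎

### 6.2. Proof of Theorem A

Take real parameters outside the analytic set of Proposition 6.1. The $q$ saddles near $\theta\in2\pi\mathbb Z$ form one orbit of $f$. Near $\theta=\pi$, the continuations of $W^u$ and $W^s$ are the graphs of two different analytic functions.

Join these graphs by a vertical segment. This gives an arc from one saddle to the next, and its images under $\mathrm{id},f,\dots,f^{q-1}$ form a closed curve around the fixed point. The image of this curve under $f$ encloses the same area. It differs from the curve only in that the segment is replaced by its image under $f^q$. Hence the oriented area between the graphs over a fundamental domain vanishes, and the graphs cross topologically.

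By Theorem 2.4, $\Sigma^E_c$ is chaotic. The horseshoe lies within $O(\varrho)$ of the retrograde orbit.

An analytic set with empty interior contains intervals of $\varrho$ for at most countably many $\mu$. Cover each rational level of $\beta$ in $\mathcal Q$ by countably many of the neighbourhoods in Proposition 6.1. Discard these values of $\mu$ and the zeros of $b_0C_+C_-$. In total we discard a countable set.

For each remaining $\mu$, every $\sigma$ with rational $\beta$ is a limit of chaotic parameters. Such $\sigma$ are dense, since $\partial_\sigma\beta\ne0$. By Proposition 3.1, $c(\mu,\cdot)$ maps onto $(-\infty,c_*(\mu))$. So the chaotic energies are dense, and they are open by Definition 1.1. ∎

The same argument shows that, for each $j$, the values of $\sigma$ with a horseshoe within $1/j$ of the retrograde orbit are open and dense. The analytic function $c(\mu,\cdot)$ is a local diffeomorphism off a discrete set. Corollary 1.4 follows by intersecting over $j$.

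## Appendix A. Computations

We prove Lemma 3.2. We write $\|\cdot\|$ and $\|\cdot\|_1$ for the $L^2$ and $L^1$ norms with respect to $d\phi/2\pi$, and $\hat f(j)$ for Fourier coefficients. Put
$$k^2=n^2-\tfrac32s=1-w,\qquad h=\tfrac19\sqrt{\min(2\mu,1)}\,|\sigma| .$$
On $\mathcal S$ we have
$$\begin{gathered}h\le\tfrac1{81},\qquad h\le\tfrac19|\sigma|,\qquad|s|\le\tfrac12h,\qquad h^2\le\tfrac2{81}|s|,\qquad\mu|\sigma|\le\tfrac1{18},\\ |a|\le\tfrac14,\qquad\mu|\sigma a|\le0.893h,\qquad\tfrac79\le|k^2|\le1 .\end{gathered} \tag{A.1}$$
Let $\rho_\flat$ be the sum of the harmonics $|j|\ge3$ of $\rho$. We work with even functions satisfying
$$|\hat\rho(0)|\le0.3h,\quad|\hat\rho(1)|\le0.85h,\quad|\hat\rho(2)|\le0.35h,\quad\|\rho_\flat'\|\le0.4h,\quad|\rho'|\le6h. \tag{A.2}$$
Then $\|\rho\|\le1.35h$, $\|\rho'\|\le1.61h$ and $|\rho|\le0.038$.

### A.1. Expansion of the Lagrangian

We have $N^2=D^2+2DZ$, where $D=n+\sigma r^2$, $Z=\Gamma-U$, and
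$$\Gamma=\frac sD\Big(\tfrac34r^4\cos2\phi+\sum_{l\ge3}a^{l-2}r^{l+2}P_l\Big),\qquad U=\frac{(r-1)^2}{2D}\Big(n^2-\tfrac12sr(r+2)\Big).$$
Let $\Gamma_j$ be $\partial_\rho^j\Gamma$ at $\rho=0$. We use $P_l(\cos\phi)=\sum m_jm_{l-j}e^{i(l-2j)\phi}$, which gives $|P_l|\le1$ and $\|P_l\|\le0.523$ for $l\ge3$.

With $t=\sigma r^2/D$, the first three $\rho$-derivatives of $r^m/D$ are $r^m/D$ times
$$m-2t,\qquad m^2-(4m+4)t+8t^2,\qquad m^3-(6m^2+12m+8)t+(24m+48)t^2-48t^3 .$$
Here $|t|\le0.121$ and $\operatorname{Re}t\ge0.88|t|$. So for $m\ge4$ these factors have moduli at most $m$, $m^2$ and $m^3$. The third minus three times the second has modulus at most $m^2(m-3)$. Further, $|r^4/D|\le1.175$, and its mean over the segment $[0,\rho]$ is at most $1.09$.

Summing over $l$ with (A.1) gives, for $j\le2$,
$$\|\Gamma_j\|\le0.4\cdot4^jh,\qquad\|\partial_\rho^j\Gamma\|\le0.47\cdot4^jh,\qquad|\partial_\rho^j\Gamma|\le0.74\cdot4^jh .$$
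The $L^1$ norms of $\partial_\rho^j\Gamma-\Gamma_j$ are at most $2.36h^2$, $9.44h^2$ and $42.4h^2$ for $j=0,1,2$. That of $(\partial^2_\rho-3\partial_\rho)\Gamma-\Gamma_2+3\Gamma_1$ is at most $14.3h^2$.

The second, third and fourth derivatives of $U$ at $0$ are
$$k^2,\qquad U_3=3k^2(1-2\sigma)-6s,\qquad k^2(7-48\sigma+48\sigma^2)-42s+48s\sigma .$$
Their moduli are at most $1$, $3$ and $7$. Majorizing the higher terms, we get
$$|U|\le0.52|\rho|^2,\qquad|U_\rho-k^2\rho|\le1.55|\rho|^2,\qquad|U_{\rho\rho}-k^2-U_3\rho|\le3.9|\rho|^2 .$$

Put $M=N-D$. Then $M=Z-M^2/2D$, and
$$\begin{aligned}N(M_\rho-Z_\rho)&=-MZ_\rho+D_\rho(Z-M),\\ N(M_{\rho\rho}-Z_{\rho\rho})&=-MZ_{\rho\rho}+2D_\rho(Z_\rho-M_\rho)+D_{\rho\rho}(Z-M)-M_\rho^2 .\end{aligned}$$
We have $|N-1|\le0.019$ and $|D_{\rho\rho}|=2|D_\rho|\le0.48$. The Cauchy–Schwarz inequality gives successively
$$\|M\|\le0.5h,\qquad\|Z_\rho\|\le3.32h,\qquad\|M_\rho\|\le3.36h,\qquad\|Z_{\rho\rho}+k^2\|\le11.8h,$$
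$$\|M-\Gamma_0\|_1\le3.45h^2,\qquad\|M_\rho-Z_\rho\|_1\le1.73h^2,\qquad\|M_{\rho\rho}-Z_{\rho\rho}-k^2\Gamma_0\|_1\le22.4h^2 .$$
Inserting these into $\mathcal L=(D+M)\sqrt{1+\rho'^2}-\sigma r^2$, we obtain
$$\begin{aligned}\mathcal L_{\rho'}&=\rho'+E_1,&\|E_1\|_1&\le1.5h^2,\\ \mathcal L_\rho&=-k^2\rho+\Gamma_1+E_2,&\|E_2\|_1&\le14.5h^2,\\ \mathcal L_{\rho\rho}&=-k^2-U_3\rho+\Gamma_2+k^2\Gamma_0+E_3,&\|E_3\|_1&\le75h^2,\\ \mathcal L_{\rho'\rho'}&=1+2\sigma\rho+\Gamma_0+E_4,&\|E_4\|_1&\le8h^2,\\ \mathcal L_{\rho\rho'}&=2\sigma\rho'+E_5,&\|E_5\|_1&\le6.5h^2 .\end{aligned}$$
For instance, $E_2$ collects $9.44+2.83+1.73+0.42$, and $E_3$ collects $42.4+7.11+22.4+2.35$. The four terms come from $\Gamma$, $U$, $M-Z$ and the square root. Combining the two $\Gamma$-terms before estimating gives $\|E_3-3E_2\|_1\le62h^2$. Bounding one factor by its supremum gives
$$\|E_1\|\le0.04h,\qquad\|E_4\|\le0.28h,\qquad\|E_5\|\le0.16h,\qquad|\mathcal L_{\rho'\rho'}-1|\le0.028 .$$

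### A.2. The nonresonant harmonics

Let $\rho$ be an extremal satisfying (A.2). Then
$$(k^2-j^2)\hat\rho(j)=\hat\Gamma_1(j)+\hat E_2(j)-ij\hat E_1(j).$$
Here $|\hat\Gamma_1(0)|\le0.057|s|$ and $|\hat\Gamma_1(2)|\le1.57|s|$. The harmonics $|j|\ge3$ of $\Gamma_1$ have norm at most $0.38h$. Therefore
$$|\hat\rho(0)|\le0.54|s|,\qquad|\hat\rho(2)|\le0.67|s|,\qquad\|\rho'_\flat\|\le0.36h. \tag{A.3}$$
For the last bound we used $\sum_{|j|\ge3}j^2/(j^2-1)^2<0.94^2$.

As $\mathcal L_{\rho'}$ vanishes at $0$ and $\pi$, we have $|\mathcal L_{\rho'}|\le\frac\pi2\|\mathcal L_\rho\|_1$. This gives $|\rho'|\le5.1h$.

### A.3. The second variation

For $0\le\beta\le\frac19$ use the basis $e^{i\lambda_j\phi}$, with $\lambda_j=j-\beta$. The second variation has the matrix $(\lambda_j^2-k^2)\delta_{jj'}+b_{jj'}$. With $m=j-j'$ and $\lambda=\lambda_j\lambda_{j'}$,
$$b_{jj'}=\big(2\sigma(m^2+\lambda)-U_3\big)\hat\rho(m)+\hat\Gamma_2(m)+(k^2+\lambda)\hat\Gamma_0(m)+\hat E_3(m)-im\hat E_5(m)+\lambda\hat E_4(m).$$
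The first bracket has modulus at most $3$ when $0\le m^2+\lambda\le8$. By (A.3),
$$\begin{gathered}|b_{\pm1,\mp1}|\le(6.01+0.39+2.01+2.38)|s|\le10.8|s|,\\ |b_{\pm1,\mp1}-6s|\le5.75|s|,\qquad|b_{11}|\le4.05|s|\quad\text{for }\beta=0 .\end{gathered} \tag{A.4}$$
The four terms come from $l=2$, from $l\ge4$, from $\hat\rho(2)$, and from the remainders.

Along an extremal the mean of $\mathcal L_\rho$ vanishes, so we may subtract three times this mean from the diagonal. The first bracket becomes $6\sigma k^2+6s+2\sigma\lambda$, and $E_3$ becomes $E_3-3E_2$. Thus
$$|b_{\pm1,\pm1}|\le(0.53+0.20+1.54+0.25)|s|=2.52|s|. \tag{A.5}$$

Put $\Delta_j=|\lambda_j^2-k^2|$. Then $\Delta_0\ge0.765$, $\Delta_{\pm2}\ge2.567$, and $\Delta_j\ge7.34$ for $|j|\ge3$. The formula for $b$ and (A.2) give
$$|b_{0,\pm1}|\le4.1h,\qquad|b_{\pm2,\pm1}|\le4.4h,\qquad|b_{\mp2,\pm1}|\le2.7h,\qquad|b_{\pm3,\pm1}|\le6.5h .$$
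For the other entries of these columns with $|j|\ge3$,
$$\Big(\sum|b_{j,\pm1}|^2/\Delta_j\Big)^{1/2}\le(0.92+0.79+0.37+0.45)h\le2.6h .$$
The terms come from $\mathcal L_{\rho\rho}-E_3$, from $E_3$, from $\mathcal L_{\rho\rho'}$ and from $\mathcal L_{\rho'\rho'}$. We use the $L^1$ bound for $E_3$ and Bessel's inequality for the others. Consequently
$$\sum_{|j|\ge3}|b_{j,\pm1}|^2/\Delta_j\le12.6h^2,\qquad\sum_{j\ne\pm1}|b_{j,\pm1}|^2/\Delta_j\le45h^2, \tag{A.6}$$
and likewise for the rows.

On the modes $j\ne\pm1$ use the norm $(\sum\Delta_j|v_j|^2)^{1/2}$. A unit vector has $\|v\|\le1.15$, $|v|\le1.68$ and $\|v'\|\le1.18$. The same four coefficients show that $b$ has norm at most
$$0.259+0.033+0.026+0.039<0.36$$
on these modes. So they can be eliminated. This changes the entries of the remaining $2\times2$ matrix by at most $45h^2/0.64\le1.74|s|$.

If $e^{2\pi i\beta}$ is a multiplier, this $2\times2$ matrix is singular. With (A.4) and (A.5), that is equation (3.2) with the stated bounds. For real $\sigma$ and $\rho$ the matrix is Hermitian.

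### A.4. The first harmonic

Split $\rho=\rho_e+\rho_o$ and $\Gamma=\Gamma_e+\Gamma_o$ into even and odd harmonics in $\phi$. The pairs $(\rho_e+t\rho_o,\ \Gamma_e+t\Gamma_o)$, $-1\le t\le1$, satisfy the estimates of A.1 as well as (A.4) and (A.6). For $t=\pm1$ they solve the Euler–Lagrange equation, by the shift $\phi\mapsto\phi+\pi$.

Test this equation against $e^{-i\phi}$, differentiate in $t$, and average over $t$. We get
$$\hat\rho(1)\,\overline{(w+b_{11}+b_{1,-1})}+\hat\Gamma_1(1)+T_1+T_2=0,$$
where the bar denotes the average in $t$. The terms are bounded as follows.

- The forcing satisfies $|\hat\Gamma_1(1)|\le0.993|sa|\le0.887h|\sigma|$.
- The term $T_1$ comes from the higher harmonics of $\rho_o$. By (A.6), $|T_1|\le\sqrt{12.6}\cdot0.4h^2\le1.42h^2$.
- The term $T_2$ is the rest of the $t$-derivative of $\mathcal L$, for which $\partial_tN=D\Gamma_o/N$. The bounds of A.1, summed over odd $l$ only, give $|T_2|\le2.9h^2$. Of this, $2.29h^2$ comes from the variation of $\partial_\rho\Gamma_o$ with $\rho$.

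By (A.4),
$$\operatorname{Re}\frac{w+b_{11}+b_{1,-1}}\sigma\ge2-|\sigma|+\big(7.5\cos\tfrac\pi8-9.8\big)\mu|\sigma|\ge1.72 .$$
Since $h^2\le h|\sigma|/9$, we conclude that $|\hat\rho(1)|\le0.8h$.

### A.5. Existence

We have shown that an extremal satisfying (A.2) satisfies all five inequalities strictly. It is also nondegenerate, since (3.2) has no solution with $\beta=0$.

Fix $\sigma$. For small $\mu$ the implicit function theorem gives an even extremal of size $O(\mu)=o(h)$, which satisfies (A.2). Compactness and the implicit function theorem continue it in $\mu$ throughout $\mathcal S$. By uniqueness of the continuation it is holomorphic in $(\mu,\sigma)$, and real for real $\sigma$. This proves Lemma 3.2. ∎
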